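\documentclass[12pt]{amsart}
\usepackage{amssymb, enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}

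\title[Vertex-transitive graphs and flat tori]
{Non-expanding vertex-transitive graphs and spectra of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda_2$ be the spectral gap of a finite connected vertex-transitive graph. We prove that the first $\lambda_2^{-c}$ Laplacian eigenvalues of the graph agree with those of a flat torus, up to a relative error $\lambda_2^{1/3}$. Here $c>0$ is an absolute constant, and nothing is assumed on the degree, the diameter or the growth. The main ingredient is an imprimitivity theorem: an irreducible representation of a finite group is monomial as soon as the generators move some unit vector by less than a fixed negative power of the dimension. We also prove that $\min\{\lambda_k,1\}\leq C(k/l)^2\lambda_l$ throughout the spectrum, which answers two questions of Mimura on eigenvalues.
\end{abstract}

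\keywords{Vertex-transitive graphs; multi-way expanders; flat tori; monomial representations}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $\Gamma=(V,E)$ is a finite connected simple graph with at least two vertices, and $x\sim y$ means that $x$ and $y$ are adjacent. We write $\E$ for the average over $V$, and give functions on $V$ the inner product $\langle f,f'\rangle=\E f\overline{f'}$. Representations are complex, and $\mathfrak{S}_k$ is the symmetric group. Constants implicit in $O(\cdot)$ are absolute.

\begin{definition}
\begin{enumerate}[$(1)$]
\item The (nonnormalized) \textit{Laplacian} of $\Gamma$ is $Lf(x)=\sum_{y\sim x}(f(x)-f(y))$. Its eigenvalues, with multiplicities, are $0=\lambda_1<\lambda_2\leq\cdots\leq\lambda_{|V|}$. We write $\lambda_k(\Gamma)$ when the graph needs to be named.
\item For a nonzero lattice $\Lambda$ in a Euclidean space, we give $\T=\mathrm{Hom}(\Lambda,U(1))$ the flat metric for which the character $\theta\mapsto\theta(\xi)$ has Laplace eigenvalue $\|\xi\|^2$. Every \textit{flat torus} is of this form. Its eigenvalues $0=\lambda_1(\T)<\lambda_2(\T)\leq\cdots$ are the numbers $\|\xi\|^2$, $\xi\in\Lambda$.
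\item An irreducible linear or projective representation is \textit{primitive} if its space is not a direct sum of two or more nonzero subspaces permuted by the group. It is \textit{monomial} if its space is a direct sum of lines permuted by the group.
\end{enumerate}
\end{definition}

A growing sequence of graphs of bounded degree is a sequence of \textit{$n$-way expanders} if $\lambda_n$ stays away from $0$. By the higher-order Cheeger inequality \cite{LGT}, this is the same as asking that the $n$-way isoperimetric constant $h_n$ stay away from $0$. For general graphs these conditions become strictly weaker as $n$ grows. Answering a question of Fujiwara, Mimura \cite{Mim} showed that they all coincide for vertex-transitive graphs. He proved the degree-free inequality $h_n\geq h_{n+1}/(10n+h_{n+1})$, by showing that a large ratio $h_{n+1}/h_n$ makes the action of the automorphism group imprimitive.

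The models for such inequalities come from Riemannian geometry. Li \cite{Li} bounded the ratio of consecutive positive eigenvalues of a compact homogeneous manifold by $5$. In nonnegative Ricci curvature, Funano--Shioya \cite{FS} found dimension-free bounds on $\lambda_k/\lambda_2$, and Liu \cite{Liu} obtained the optimal order $k^2$. Liu--Peyerimhoff \cite{LP} proved a version for nonnegatively curved graphs, with a constant that depends on the degree. Mimura observed that Li's bound fails for vertex-transitive graphs in general, and he left the following open.

\begin{question}[{\cite[Question~9.1(3), (4)]{Mim}}]\label{q:M}
Let $\Gamma$ be vertex-transitive.
\begin{enumerate}[$(1)$]
\item Does $\lambda_n$ control $\lambda_{n+1}$, independently of the degree, when $\lambda_n$ is below some critical value?
\item How does $\lambda_n$ compare with $\lambda_2$?
\end{enumerate}
\end{question}

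Both items are special cases of the problem of finding \textit{all} relations among the first eigenvalues.

\begin{question}\label{q:all}
Which sequences $(\lambda_2,\ldots,\lambda_n)$ occur, asymptotically and up to scale, for vertex-transitive graphs with $\lambda_2\to0$?
\end{question}

Our main theorem answers Question~\ref{q:all}, and it allows $n$ to grow polynomially in $1/\lambda_2$.

\begin{mthm}[Main Theorem]\label{thm:A}
There is an absolute constant $c>0$ with the following property. Let $\Gamma$ be a finite connected vertex-transitive graph, and let $n$ be an integer with $2\leq n\leq\lambda_2(\Gamma)^{-c}$. Then $n\leq|V|$, and there is a flat torus $\T$ such that
\[
|\lambda_k(\Gamma)-\lambda_k(\T)|\leq\lambda_2(\Gamma)^{1/3}\,\lambda_k(\Gamma)\qquad(1\leq k\leq n).
\]
Moreover, there are an isometric action of $\Aut(\Gamma)$ on $\T$ and an equivariant map $\Phi\colon V\to\T$ with the following property. Every eigenspace of $\Gamma$ with eigenvalue less than $\lambda_n(\Gamma)$ has an orthonormal basis each member of which is uniformly within $\lambda_2(\Gamma)^{1/3}$ of $\chi\circ\Phi$ for some character $\chi$ of $\T$.
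\end{mthm}

The range of $n$ is optimal up to the value of $c$: the statement is false for $c>1/2$ (Example~\ref{ex:range}). The dimension of $\T$ may grow with $n$, which allows for eigenvalues of high multiplicity. Conversely, all flat tori occur.

\begin{corollary}\label{cor:limits}
Fix $n\geq2$. The limits of the vectors $(\lambda_k/\lambda_2)_{2\leq k\leq n}$ along sequences of finite connected vertex-transitive graphs with $\lambda_2\to0$ form exactly the closure of the set of vectors $(\lambda_k(\T)/\lambda_2(\T))_{2\leq k\leq n}$, where $\T$ runs over flat tori.
\end{corollary}

Inequalities between the first eigenvalues are thus reduced to the geometry of numbers. Here are three instances.

\begin{corollary}\label{cor:sharp}
Let $\Gamma$ be vertex-transitive and $2\leq k\leq\lambda_2^{-c}-1$. With some $\varepsilon=O(\lambda_2^{1/3})$, we have
\[
\sqrt{\lambda_{k+1}}\leq(1+\varepsilon)\bigl(\sqrt{\lambda_k}+\sqrt{\lambda_2}\bigr),\qquad
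\lambda_k\leq(1+\varepsilon)\lfloor k/2\rfloor^2\lambda_2,
\]
and $\lambda_{k+1}\leq(1+\varepsilon)\lambda_k$ if $k$ is even. In particular, $\lambda_{k+1}\leq(4+O(\lambda_2^{1/3}))\lambda_k$.
\end{corollary}

Long cycles show that the constants $4$ and $\lfloor k/2\rfloor^2$ are best possible.

As in \cite{Mim}, the underlying mechanism is imprimitivity. Here it concerns the linear action on an eigenspace, and it holds for all finite groups and all generating sets.

\begin{mthm}\label{thm:B}
There is an absolute constant $C_0$ with the following property. Let $G$ be a finite group generated by a set $S$, and let $\cV$ be an irreducible unitary representation of $G$ of dimension $m$. If some unit vector $v\in\cV$ satisfies
\[
\|sv-v\|<m^{-C_0}\qquad\textrm{for all }s\in S,
\]
then $\cV$ is monomial.
\end{mthm}

The proof of Theorem~\ref{thm:B} uses the classification of finite simple groups. Our third theorem is elementary, and has no restriction on the indices.

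\begin{mthm}\label{thm:C}
Let $\Gamma$ be a finite connected vertex-transitive graph. For $2\leq l\leq k\leq|V|$,
\[
\min\{\lambda_k,1\}\leq2^{16}\Bigl(\frac{k}{l}\Bigr)^2\lambda_l.
\]
\end{mthm}

This settles Question~\ref{q:M}: we have $\lambda_{n+1}\leq2^{18}\lambda_n$ whenever $\lambda_n<2^{-18}$, and $\min\{\lambda_n,1\}\leq2^{14}n^2\lambda_2$ always.

Tori have appeared before in connection with finite homogeneous spaces, through Jordan's theorem on finite linear groups. Turing \cite{Tur} proved that a connected compact Lie group which can be approximated by finite groups is abelian. Gelander \cite{Gel} deduced that a manifold which is a Gromov--Hausdorff limit of finite homogeneous metric spaces is a torus. Benjamini--Finucane--Tessera \cite{BFT} showed that vertex-transitive graphs whose diameter is at least a fixed power of their size subconverge, after rescaling, to Finsler tori. These results concern distances, and they need a compactness or diameter hypothesis. Closest to our approach is the work of Lee--Makarychev \cite{LM}. For Cayley graphs with bounded doubling constant, they bound the multiplicity of $\lambda_2$, and apply Jordan's theorem to that eigenspace to find a subgroup of bounded index with a large cyclic quotient. We take from them the idea of studying the linear group acting on an eigenspace. The index in Jordan's theorem can be as large as $(m+1)!$ in dimension $m$, however, and Theorem~\ref{thm:B} is what gives a polynomial range in Theorem~\ref{thm:A}.

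\medskip
\noindent\textbf{Plan of the proof of Theorem~\ref{thm:A}.}
We first prove Theorem~\ref{thm:C}, which shows that $\lambda_n$ is small. The rest has four steps.

\noindent\textbf{Step~1.} For an irreducible projective representation $\cU$ of a finite simple group, we find a conjugation-invariant spanning set of $\End(\cU)$ whose size is polynomial in $\dim\cU$.

\noindent\textbf{Step~2.} We extend this to all finite primitive linear groups. A transitive permutation representation of small degree has a large spectral gap for every generating set, and Theorem~\ref{thm:B} follows.

\noindent\textbf{Step~3.} By Theorem~\ref{thm:B}, the low eigenspaces have bases that are permuted up to scalars. We show that each basis function is close to a plane wave $\exp(i\int\omega)$, where $\omega$ is a harmonic $1$-form with periods in $2\pi\Z$.

\noindent\textbf{Step~4.} These forms generate a lattice. We prove that the plane waves of \textit{all} short vectors of this lattice are almost orthogonal, and compare the two spectra. The common stabilizer of the forms may have superpolynomial index. The argument avoids it by using only two of the generating forms at a time.

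\medskip
\noindent\textbf{Organization of this paper.}
Section~\ref{sec:C} proves Theorem~\ref{thm:C}, and Section~\ref{sec:ex} gives examples. Sections~\ref{sec:simple}--\ref{sec:lattice} carry out the four steps. Section~\ref{sec:cfsg} explains what is independent of the classification, and Section~\ref{sec:q} lists open problems.

\section{A universal inequality for eigenvalue ratios}\label{sec:C}

We use the spectral embedding of a vertex-transitive graph, as in Lyons--Oveis Gharan \cite{LO}. We build from it a positive kernel, and estimate its Hilbert--Schmidt norm from both sides.

\begin{proof}[Proof of Theorem~$\ref{thm:C}$]
Put $\lambda=\lambda_l$, $\mu=\min\{\lambda_k,1\}$ and $t=\mu/(4\lambda)$. We may assume that $t\geq1$. Let $f_1=1,f_2,\ldots,f_N$ be a real orthonormal eigenbasis of the sum of all eigenspaces with eigenvalue at most $\lambda$. Then $N\geq l$. Set
\[
F=N^{-1/2}(f_1,\ldots,f_N),\qquad\psi(x,y)=F(x)\cdot F(y),\qquad\rho(x,y)=|F(x)-F(y)|.
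\]
The kernel $\psi$ does not depend on the basis, so it is $\Aut(\Gamma)$-invariant. By transitivity, $\psi(x,x)=1$ and $\rho^2=2-2\psi$, and for every $x$,
\begin{equation}\label{eq:psi}
\E_y\psi(x,y)=\E_y\psi(x,y)^2=\frac1N,\qquad\sum_{y\sim x}(1-\psi(x,y))=\frac1N\sum_{j\leq N}\lambda_j\leq\lambda.
\end{equation}
Fix a vertex $o$.

The kernel $K=\psi e^{-t(1-\psi)}$ is positive semidefinite by the Schur product theorem. The operator $Kf(x)=\E_yK(x,y)f(y)$ has trace $1$. Since $1-ab\leq(1-a)+(1-b)$ for $a,b\leq1$, we have $1-K\leq(1+t)(1-\psi)$ pointwise. Hence
\[
\tr(LK)=\E_x\sum_{y\sim x}(1-K(x,y))\leq(1+t)\lambda\leq\lambda_k/2.
\]
Let $P$ be the orthogonal projection onto the first $k-1$ eigenfunctions. As $L\geq\lambda_k(I-P)$, we get $\tr(PK)\geq1/2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lower}
\frac1{4k}\leq\tr(K^2)=\E_y\bigl[\psi(o,y)^2e^{-t\rho(o,y)^2}\bigr].
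\end{equation}

Let $v(r)$ be the proportion of vertices in a closed $\rho$-ball of radius $r$; it does not depend on the center. By \eqref{eq:psi}, we have $v(1)\leq4/N$, every edge has $\rho$-length at most $\sqrt{2\lambda}$, and some vertex $y$ has $\rho(o,y)\geq1$. Suppose that $\sqrt{2\lambda}\leq r\leq1/5$, and fix a path from $o$ to $y$. For each integer $j$ with $0\leq3jr\leq1-2r$, let $x_j$ be the first vertex on the path with $\rho(o,x_j)\geq3jr$. Then $\rho(o,x_j)<3jr+r$. So the balls of radius $r$ about the $x_j$ are disjoint and lie in the ball of radius $1$ about $o$. There are at least $1/(5r)$ of them, and thus $v(r)\leq20r/N$.

Put $w(r)=\E_y[\psi(o,y)^2\mathbf{1}_{\rho(o,y)\leq r}]$. This function is nondecreasing and at most $\min\{v(r),1/N\}$. Therefore $w(r)\leq20(r+\sqrt{2\lambda})/N$ for all $r\geq0$. Since $2\lambda\leq1/(2t)$, the right-hand side of \eqref{eq:lower} equals
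\[
\int_0^\infty2tre^{-tr^2}w(r)\,dr\leq\frac{20}{N}\Bigl(\frac{\sqrt\pi}{2\sqrt t}+\frac1{\sqrt{2t}}\Bigr)\leq\frac{32}{l\sqrt t}.
\]
We conclude that $\sqrt t\leq128k/l$, which is the assertion.
\end{proof}

\section{Examples}\label{sec:ex}

We first record that every flat torus satisfies, for $k\geq2$ and $j\geq1$,
\begin{equation}\label{eq:tori}
\sqrt{\lambda_{k+1}(\T)}\leq\sqrt{\lambda_k(\T)}+\sqrt{\lambda_2(\T)},\quad
\lambda_k(\T)\leq\lfloor k/2\rfloor^2\lambda_2(\T),\quad
\lambda_{2j}(\T)=\lambda_{2j+1}(\T).
\end{equation}
Indeed, take $\xi\in\Lambda$ with $\|\xi\|^2=\lambda_k(\T)$, and a shortest nonzero $\eta\in\Lambda$ with $\langle\xi,\eta\rangle\geq0$. Then $\xi+\eta$ is strictly longer than $\xi$, which gives the first inequality. The second comes from the multiples of $\eta$, and the equality from $\Lambda=-\Lambda$.

\begin{example}\label{ex:range}
Let $\Gamma$ be the Cartesian product of the cycle of length $N$ and the complete graph on $M\geq100$ vertices. This is a variant of an example in \cite[Section~3]{Mim}. The first $N$ eigenvalues are those of the cycle, so $\lambda_2\sim4\pi^2/N^2$ and $\lambda_N\leq4$, whereas $\lambda_{N+1}=M$. By \eqref{eq:tori}, the conclusion of Theorem~\ref{thm:A} fails for $n=N+1\sim2\pi\lambda_2^{-1/2}$. The same graphs show that Theorem~\ref{thm:C} needs a truncation of $\lambda_k$, and that its exponent $2$ is optimal.
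\end{example}

\begin{example}\label{ex:tori}
Let $\T$ correspond to the lattice $\Z^d$ with a positive definite quadratic form $Q$. Choose a centered ellipsoid $B\subseteq\mathbb{R}^d$ such that $\int_B(s\cdot\xi)^2ds$ is proportional to $Q(\xi)$. Put $S_R=(\Z^d\cap RB)\setminus\{0\}$ and $Q_R(\xi)=\sum_{s\in S_R}(s\cdot\xi)^2$. For large $R$, the set $S_R$ contains the standard basis. For $N$ large in terms of $R$, the Cayley graph of $(\Z/N\Z)^d$ with respect to $S_R$ has the eigenvalues
\[
\sum_{s\in S_R}\bigl(1-\cos(2\pi s\cdot\xi/N)\bigr),\qquad\xi\in\Z^d\cap(-N/2,N/2]^d.
\]
These are at least $|\xi|^2/N^2$, and are asymptotic to $2\pi^2Q_R(\xi)/N^2$ for fixed $\xi$ as $N\to\infty$. As $R\to\infty$, the form $R^{-d-2}Q_R$ tends to a positive multiple of $Q$. A diagonal sequence of these graphs therefore has $\lambda_2\to0$ and $\lambda_k/\lambda_2\to\lambda_k(\T)/\lambda_2(\T)$ for all $k$.
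\end{example}

\begin{example}
For $m\geq4$, the standard $m$-dimensional representation of $\mathfrak{S}_{m+1}$ is not monomial, because there is no subgroup of index $m$. The unit vector whose coordinates form an arithmetic progression is moved by $O(m^{-3/2})$ by each adjacent transposition. So Theorem~\ref{thm:B} requires $C_0\geq3/2$.
\end{example}

\section{Step~1: invariant spanning sets for simple groups}\label{sec:simple}

A representation of a finite group has an invariant spanning set of size at most $r$ if and only if it embeds in a permutation representation of degree at most $r$. This follows from complete reducibility, and we use it freely. Groups act on spaces of endomorphisms by conjugation.

\begin{proposition}\label{prop:simple}
There is an absolute constant $C_2$ such that the following holds. Let $T$ be a nonabelian finite simple group with an irreducible projective representation $\cU$ of dimension $u\geq2$. Then $|\Out(T)|\leq u^{C_2}$, and $\End(\cU)$ has a $T$-invariant spanning set of size at most $u^{C_2}$.
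\end{proposition}

For alternating groups we need the following consequence of the hook length formula. Much finer estimates of this kind are due to Larsen--Shalev \cite{LSh}.

\begin{lemma}\label{lem:sym}
There is an absolute constant $B$ such that every irreducible representation of $\mathfrak{S}_k$, of dimension $d$, contains a line invariant under a Young subgroup of index at most $Bd^2$.
\end{lemma}

\begin{proof}
We use induction on $k$. Let $k_0$ be a large constant and $B=k_0!$, so that we may assume $k\geq k_0$. Let the representation correspond to the partition $\beta$, with transpose $\beta'$, and write $d=d_\beta$. After twisting by the sign character, we may assume that $a=\beta_1\geq\beta_1'$. The case $a=k$ is trivial, so let $s=k-a\geq1$.

Let $\gamma$ be $\beta$ with its first row removed. By Pieri's rule, the restriction to $\mathfrak{S}_a\times\mathfrak{S}_s$ contains the product of the trivial representation and the representation $\gamma$. By induction, it suffices to show that $(d_\beta/d_\gamma)^2\geq\binom ka$. The hook length formula gives
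\[
\frac{d_\beta}{d_\gamma}=\binom ka\frac1P,\qquad P=\prod_{j=1}^a\Bigl(1+\frac{c_j}{a-j+1}\Bigr),\qquad c_j=\beta_j'-1.
\]
The integers $c_j$ are nonincreasing, lie in $[0,a)$, and have sum $s$. We must show that $P^2\leq\binom ka$.

If $k\geq16a$, then $P\leq\binom{2a}{a}\leq4^a$ and $\binom ka\geq16^a$.

Suppose that $k<16a$. The factors of $P$ with $j\leq a/2$ have product at most $e^{2s/a}\leq e^{30}$. For $j>a/2$ we have $c_j\leq s/j<2s/a<30$. If $s\leq a/2$, these $c_j$ vanish; so $P\leq e^{30}$, while $\binom ka\geq k$. If $s>a/2$, then $P\leq e^{30}\binom{a+30}{30}$, while $\binom ka\geq2^{a/2}$ and $a>k/16$. In both cases $P^2\leq\binom ka$ once $k_0$ is large.
\end{proof}

For classical groups we use the character levels of Guralnick--Larsen--Tiep \cite{GLT1,GLT2}. Let $\widehat T$ be one of $\mathrm{SL}_D(q)$, $\mathrm{SU}_D(q)$, $\mathrm{Sp}_D(q)$ and $\Omega^{\pm}_D(q)$, with $D\geq30$. In the orthogonal case, $D$ may be odd if $q$ is odd. Let $\tau$ be the permutation character of $\widehat T$ on the vectors of its natural module, so that $\tau(1)\leq q^{2D}$. The unitary Weil character is $\zeta(g)=(-1)^D(-q)^{\dim\ker(g-1)}$. Define a set $\Theta$ of characters of $\widehat T$ as follows.
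\begin{itemize}
\item For $\mathrm{SL}_D(q)$ and $\Omega_D^\pm(q)$, let $\Theta=\{\tau\}$.
\item For $\mathrm{SU}_D(q)$, let $\Theta=\{\zeta\}$.
\item For $\mathrm{Sp}_D(q)$ with $q$ even, let $\Theta=\{\tau,\zeta\}$.
\item For $\mathrm{Sp}_D(q)$ with $q$ odd, let $\Theta$ consist of the two Weil characters of degree $q^{D/2}$.
\end{itemize}
Every $\theta\in\Theta$ satisfies $|\theta|^2\in\{\tau,\tau^2\}$; for the last case see \cite[Proposition~3.1]{GLT2}. The \textit{level} of an irreducible character $\chi$ is the least $\ell$ such that $\chi$ occurs in a product of $\ell$ members of $\Theta$. For orthogonal groups, \cite{GLT2} uses both $\tau$ and $\zeta$, but these coincide on $\Omega_D^\pm(q)$ by \cite[Lemma~3.3]{GLT2}. We quote the following bounds in slightly weakened form, with the numbering of the arXiv versions.

\begin{theorem}[{\cite[Theorem~1.2, Lemma~2.2]{GLT1}, \cite[Theorem~1.5, Lemma~3.4]{GLT2}}]\label{thm:GLT}
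Let $\chi$ be an irreducible character of $\widehat T$ of level $\ell$, and put $h=\lceil\ell/3\rceil$.
\begin{enumerate}[$(1)$]
\item For $\mathrm{SL}_D(q)$ and $\mathrm{SU}_D(q)$, we have $\ell\leq D$ and $\chi(1)\geq q^{\ell(D-\ell)}/(2q+2)$. If $\ell\geq D/2$, then also $\chi(1)\geq\frac23q^{D^2/4-3}$.
\item For $\mathrm{Sp}_D(q)$ with $q$ odd, we have $\ell\leq D+1$ and $\chi(1)\geq q^{h(D-h-1)/2}$.
\item For $\mathrm{Sp}_D(q)$ with $q$ even and for $\Omega^\pm_D(q)$, we have $\ell\leq D/2+1$ and $\chi(1)\geq q^{h(D-2h-2)}$.
\end{enumerate}
\end{theorem}

Since $D\geq30$, each of the three cases gives
\begin{equation}\label{eq:level}
\chi(1)\geq q^{D\ell/10}.
\end{equation}

\begin{proof}[Proof of Proposition~$\ref{prop:simple}$]
The representation $\End(\cU)$ is a sum of at most $u^2$ irreducibles, each of dimension at most $u^2$. So, besides bounding $|\Out(T)|$, it suffices to find for each of them an invariant spanning set of size $u^{O(1)}$. If $|T|=u^{O(1)}$, the orbit of any nonzero vector will do. As $u\geq2$, we may therefore discard finitely many groups. By the classification, $T$ is then alternating or of Lie type.

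Let $T$ be alternating of degree $k\geq7$. Then $|\Out(T)|=2$. An irreducible constituent $\cW$ of $\End(\cU)$ is a quotient of the restriction of an irreducible representation of $\mathfrak{S}_k$ of dimension at most $2u^2$. A Young subgroup acts on an invariant line by signs. Lemma~\ref{lem:sym} thus gives a nonzero vector whose $\mathfrak{S}_k$-orbit has at most $8Bu^4$ elements. This orbit spans, and its image in $\cW$ is the desired set.

Let $T$ be of Lie type, of rank $r$ over $\mathbb{F}_q$. The bounds of Landazuri--Seitz \cite{LS} give $u\geq q^{c'r}$ for an absolute constant $c'>0$. Also $|\Out(T)|=O(r\log q)$ and $|T|\leq q^{O(r^2)}$; see \cite[Chapter~5]{KL}. This bounds $\Out(T)$ and disposes of the groups of bounded rank. Hence we may assume that $T$ is the quotient of one of the groups $\widehat T$ above by its center.

If $T$ is orthogonal, regard an irreducible constituent of $\End(\cU)$ as a representation of $\widehat T$, and let $\ell$ be its level. It occurs in the permutation character $\tau^\ell$, whose degree is $q^{D\ell}\leq u^{20}$ by \eqref{eq:level}.

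In the other cases $\widehat T$ is the universal covering group of $T$, with finitely many exceptions \cite[Section~5.1]{KL}. So $\cU$ lifts to a linear representation of $\widehat T$, with character $\chi$ of level $\ell$, say. If $\chi$ occurs in $\theta_1\cdots\theta_\ell$, then the character $\chi\overline\chi$ of $\End(\cU)$ is contained in $|\theta_1|^2\cdots|\theta_\ell|^2=\tau^j$ for some $j\leq2\ell$. This is a permutation character of degree at most $q^{4D\ell}\leq u^{40}$. Since $\widehat T$ acts on $\End(\cU)$ through $T$, the proof is complete.
\end{proof}

\section{Step~2: proof of Theorem~\ref{thm:B}}\label{sec:prim}

The reduction to simple groups in the next proof is standard Clifford theory. Compare Collins \cite{Col} and Green \cite{Gr}, who apply the classification to other quantitative problems on finite linear groups.

\begin{proposition}\label{prop:prim}
There is an absolute constant $C_1$ such that, for every primitive irreducible projective representation $\cV$ of a finite group, $\End(\cV)$ has an invariant spanning set of size at most $(\dim\cV)^{C_1}$.
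\end{proposition}

\begin{proof}
We take $C_1=\max\{3,2C_2\}$ and use induction on $m=\dim\cV$. The case $m=1$ is clear. For $m\geq2$, let $G$ be the preimage in $\mathrm{SL}(\cV)$ of the image of the group in $\mathrm{PGL}(\cV)$. It is finite and contains the group $Z$ of all scalars in $\mathrm{SL}(\cV)$. Let $H/Z$ be a minimal normal subgroup of $G/Z$.

The isotypic components of $\cV$ under $H$ are permuted by $G$, so there is only one. Thus $\cV=\cU\otimes\cW$, where $H$ acts irreducibly on $\cU$ and trivially on $\cW$. Since $H\neq Z$, we have $u=\dim\cU\geq2$. The linear span of $H$ is $\cA=\End(\cU)\otimes1$. The group $G$ normalizes $\cA$ and its commutant $1\otimes\End(\cW)$. As automorphisms of matrix algebras are inner, each $g\in G$ has the form $g_1\otimes g_2$, and $g\mapsto g_2$ is a projective representation on $\cW$. It is irreducible and primitive, because an invariant subspace or decomposition of $\cW$ could be tensored with $\cU$. By induction, $1\otimes\End(\cW)$ has a $G$-invariant spanning set $Y$ with $|Y|\leq(m/u)^{C_1}$.

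It now suffices to find a $G$-invariant spanning set $X$ of $\cA$ with $|X|\leq u^{C_1}$. The products $xy$, with $x\in X$ and $y\in Y$, will then form the required set.

Suppose first that $H/Z$ is abelian. By Schur's lemma, each $a\in H\setminus Z$ fails to commute with some $b\in H$. Then $bab^{-1}=za$ with a scalar $z\neq1$, so $a$ has trace zero on $\cU$. The character of $\cU$ has norm one, and therefore $|H/Z|=u^2$. Let $X$ consist of all scalar multiples of elements of $H$ that have determinant $1$ on $\cU$. This set is $G$-invariant, spans $\cA$, and has $u^3$ elements.

Otherwise $H/Z=T_1\times\cdots\times T_b$, where the $T_i$ are nonabelian simple groups permuted transitively by $G$. Let $H_i$ be the preimage of $T_i$ in $H$, and $\cA_i$ its linear span. If $g\in G$ centralizes $T_i$, then $x\mapsto[g,x]$ is a homomorphism $H_i\to Z$ which factors through $T_i$, and so is trivial. Hence $g$ centralizes $H_i$.

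In particular, the semisimple algebras $\cA_i$ commute with each other. They generate $\cA$, so their centers consist of scalars. It follows that $\cA_i\cong\End(\cU_i)$ and $\cA\cong\cA_1\otimes\cdots\otimes\cA_b$, where $\cU_i$ is an irreducible projective representation of $T_i$. These have a common dimension $u_1\geq2$, and $u=u_1^b$.

Proposition~\ref{prop:simple} gives an $H_1$-invariant spanning set $X_0$ of $\cA_1$ with $|X_0|\leq u_1^{C_2}$. Let $G_1$ be the normalizer of $H_1$. By the remark on centralizers, an element of $G_1$ that induces an inner automorphism of $T_1$ preserves $X_0$. So the union $X_1$ of the $G_1$-conjugates of $X_0$ has at most $|\Out(T_1)||X_0|\leq u_1^{2C_2}$ elements. Put $X_i=gX_1g^{-1}$, where $g$ is any element that conjugates $H_1$ to $H_i$; this does not depend on $g$. The sets $X_i$ commute elementwise and are permuted by $G$. Hence $X=X_1X_2\cdots X_b$ is a $G$-invariant spanning set of $\cA$, and $|X|\leq u^{2C_2}$.
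\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:B}$]
Suppose that $\cV$ is not monomial, and that a unit vector $v$ satisfies $\|sv-v\|\leq\delta$ for all $s\in S$. We bound $\delta$ from below.

By taking a minimal subgroup from which $\cV$ is induced, we can write $\cV=\cV_1\oplus\cdots\oplus\cV_r$, where $G$ permutes the summands transitively, and the stabilizer of each summand acts irreducibly and primitively on it. Their dimension $m'=m/r$ is at least $2$. The sum is orthogonal, because the invariant inner product on $\cV$ is unique up to scale. We may assume that the projection of $v$ to $\cV_1$ has norm at least $r^{-1/2}$. Let $w$ be this projection, normalized to length $1$.

The stabilizer $M$ of $\cV_1$ has index $r$. By Schreier's lemma, it is generated by a set $S'$ of words of length less than $2r$ in $S\cup S^{-1}$. The projection to $\cV_1$ commutes with $M$, so $\|sw-w\|\leq2r^{3/2}\delta$ for $s\in S'$. Consider $a=ww^*-I/m'\in\End(\cV_1)$. In the Hilbert--Schmidt norm,
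\[
\|a\|^2=1-1/m'\geq1/2,\qquad\|sas^{-1}-a\|\leq4r^{3/2}\delta\quad(s\in S').
\]
By Schur's lemma, the average of $a$ over $M$ is zero.

By Proposition~\ref{prop:prim}, $\End(\cV_1)$ embeds equivariantly in $\ell^2(X)$ for an $M$-set $X$ with $|X|\leq(m')^{C_1}$. Equivalent unitary representations are unitarily equivalent, so we may take the embedding to be isometric. The image $\phi$ of $a$ has sum zero on each orbit, and $|\phi(sx)-\phi(x)|\leq4r^{3/2}\delta$ for $s\in S'$ and $x\in X$. Two points of an orbit are joined by fewer than $|X|$ such steps. Hence $|\phi|\leq4r^{3/2}|X|\delta$ everywhere, and
\[
2^{-1/2}\leq\|\phi\|\leq4(r|X|)^{3/2}\delta\leq4m^{3C_1/2}\delta.
\]
Since $m\geq2$, the theorem follows with $C_0=3C_1/2+3$.
\end{proof}

\section{Step~3: low eigenfunctions are plane waves}\label{sec:waves}

From now on, $\Gamma$ is vertex-transitive, $G=\Aut(\Gamma)$, and $o$ is a fixed vertex. The use of harmonic forms below is modeled on the theory of crystal lattices and their Albanese tori; see Kotani--Sunada \cite{KS}.

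A \textit{form} is an antisymmetric function $\omega(x,y)$ on ordered pairs of adjacent vertices. We put
\[
\|\omega\|^2=\tfrac12\,\E_x\sum_{y\sim x}|\omega(x,y)|^2,\qquad df(x,y)=f(y)-f(x),
\]
so that $\|df\|^2=\langle Lf,f\rangle$. A form is \textit{harmonic} if $\sum_{y\sim x}\omega(x,y)=0$ for every $x$, or equivalently if it is orthogonal to all $df$. Its \textit{periods} are its sums along closed walks. Let $\cH$ be the group of real harmonic forms with all periods in $2\pi\Z$. A harmonic form is determined by its periods, so $\cH$ is discrete.

For $\omega\in\cH$, define the \textit{plane wave} $e_\omega(x)=\exp(i\int_o^x\omega)$, where the integral is the sum along any walk from $o$ to $x$. Then
\[
e_{\omega+\omega'}=e_\omega e_{\omega'},\qquad e_\omega(y)=e_\omega(x)e^{i\omega(x,y)}\quad(x\sim y),\qquad\|de_\omega\|\leq\|\omega\|.
\]

\begin{lemma}\label{lem:index}
Let $M$ be a subgroup of $G$ of index at most $r$, and let $u$ be an $M$-invariant function on $V$.
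\begin{enumerate}[$(1)$]
\item If $u\geq0$, then $\max u\leq r\,\E u$.
\item For all $x,y\in V$, we have $|u(x)-u(y)|\leq\sqrt{2r^3}\,\|du\|$.
\item The function $u-\E u$ is a sum of eigenfunctions with eigenvalues at least $1/(2r^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $M$-orbit has at least $|V|/r$ vertices, which gives $(1)$. Applying $(1)$ to $x\mapsto\sum_{y\sim x}|du(x,y)|^2$ shows that $|du|\leq\sqrt{2r}\,\|du\|$ on every edge. The quotient graph on the $M$-orbits is connected and has at most $r$ vertices, so $(2)$ follows. Finally, $L$ preserves the space of $M$-invariant functions of mean zero, and $(2)$ gives $\|u\|^2\leq2r^3\langle Lu,u\rangle$ on this space.
\end{proof}

\begin{proposition}\label{prop:waves}
There is an absolute constant $C_3$ such that the following holds. Let $n\geq2$ and $\mu\leq n^{-C_3}$, and put $\eta=\sqrt{2n^3\mu}$. Let $\cE$ be a sum of eigenspaces of $L$ with eigenvalues at most $\mu$, of dimension $N\leq n$. Then there are an orthonormal eigenbasis $f_1,\ldots,f_N$ of $\cE$ and distinct forms $\omega_1,\ldots,\omega_N\in\cH$, permuted by $G$, such that
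\[
\|f_j-e_{\omega_j}\|_\infty=O(\eta),\qquad\|\omega_j\|^2\leq(1+O(\eta))\langle Lf_j,f_j\rangle.
\]
\end{proposition}

\begin{proof}
We take $C_3$ so large that $\sqrt{2\mu}<n^{-C_0}$ and that $\eta$ is below a suitable absolute constant.

Decompose the eigenspaces in $\cE$ orthogonally into irreducible representations of $G$. Let $\cV$ be one of them, with eigenvalue $\lambda$ and orthonormal basis $\phi_1,\ldots,\phi_m$. The vectors $v_x=m^{-1/2}\sum_j\overline{\phi_j(x)}\phi_j$ do not depend on the basis, and satisfy $gv_x=v_{gx}$. Averaging over $x$ and using transitivity, we find
\[
\|v_x\|=1,\qquad\sum_{y\sim x}\|v_x-v_y\|^2=2\lambda.
\]
As $\Gamma$ is connected, the elements $s$ with $so=o$ or $so\sim o$ generate $G$. Each of them moves $v_o$ by at most $\sqrt{2\lambda}<m^{-C_0}$. By Theorem~\ref{thm:B}, $\cV$ is a sum of lines permuted by $G$, and these lines are orthogonal as in Section~\ref{sec:prim}. Thus $\cE$ has an orthonormal eigenbasis $f_1,\ldots,f_N$ whose lines are permuted by $G$.

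Let $f$ be one of the $f_j$, with eigenvalue $\lambda$. The stabilizer $M$ of $\C f$ has index at most $n$, and $|f|$ and $|df|$ are $M$-invariant. We have $\|d|f|\|\leq\|df\|=\sqrt\lambda$ and $\E|f|^2=1$. Lemma~\ref{lem:index} therefore gives
\[
\bigl||f|-1\bigr|\leq\eta\ \textrm{ at every vertex},\qquad|df|\leq\sqrt{2n\lambda}\leq\eta\ \textrm{ on every edge}.
\]
Hence $\alpha(x,y)=\arg(f(y)/f(x))\in(-\pi,\pi)$ is well defined and is $O(\eta)$. It is an $M$-invariant real form with periods in $2\pi\Z$. From
\[
|df(x,y)|^2\geq4|f(x)||f(y)|\sin^2(\alpha(x,y)/2)\geq(1-O(\eta))\,\alpha(x,y)^2
\]
we get $\|\alpha\|^2\leq(1+O(\eta))\lambda$.

Write $\alpha=\omega+du$, where $\omega$ is harmonic and $u$ is real with mean zero. This decomposition is unique, so $u$ is $M$-invariant. It is orthogonal, so $\|\omega\|\leq\|\alpha\|$ and $\|du\|\leq\|\alpha\|$. Moreover $\omega\in\cH$, and $\|u\|_\infty=O(\eta)$ by Lemma~\ref{lem:index}. The functions $f/|f|$ and $e^{iu}e_\omega$ have the same ratio along every edge. After multiplying $f$ by a scalar of modulus one, we have $f=|f|e^{iu}e_\omega$, and so $\|f-e_\omega\|_\infty=O(\eta)$.

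The form $\omega$ depends only on the line $\C f$, and does so equivariantly. Therefore $G$ permutes the forms $\omega_j$ obtained from the $f_j$. They are distinct, since $\|f_i-f_j\|=\sqrt2$ for $i\neq j$ and $\eta$ is small.
\end{proof}

\section{Step~4: the lattice and the proof of Theorem~\ref{thm:A}}\label{sec:lattice}

Proposition~\ref{prop:waves} attaches a lattice vector to each low eigenfunction. To go back, we need the following lemma. Note that a short lattice vector need not be a short sum of generators, and that its $G$-orbit may be large.

\begin{lemma}\label{lem:orth}
Let $\Sigma\subseteq\cH$ be a $G$-invariant set of at most $n$ forms, and let $\Lambda$ be the group it generates. If $\omega,\omega'\in\Lambda$ have norms at most $R$, then
\[
\langle e_\omega,e_{\omega'}\rangle=\delta_{\omega\omega'}+O(n^4R),\qquad
\langle Le_\omega,e_{\omega'}\rangle=\|\omega\|^2\delta_{\omega\omega'}+O(n^4R^3).
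\]
\end{lemma}

\begin{proof}
For a real form $\omega$, put $q_\omega(x)=\frac12\sum_{y\sim x}\omega(x,y)^2$, so that $\E q_\omega=\|\omega\|^2$. Let $\beta_1,\ldots,\beta_r$ be an orthonormal basis of the real span of $\Sigma$. The function $\sum_aq_{\beta_a}$ does not depend on the basis. It is therefore $G$-invariant, and equal to the constant $r\leq n$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:q}
0\leq q_\omega\leq n\|\omega\|^2\qquad(\omega\in\Lambda).
\end{equation}

For $\omega\in\Lambda$, the function $q_\omega$ is a linear combination of the functions
\[
x\mapsto\sum_{y\sim x}\sigma(x,y)\sigma'(x,y)\qquad(\sigma,\sigma'\in\Sigma).
\]
Each of these is invariant under a subgroup of index at most $n^2$. By Lemma~\ref{lem:index}(3), $p_\omega=q_\omega-\|\omega\|^2$ lies in the sum of the eigenspaces with eigenvalue at least $1/(2n^6)$. The projection of any function $f$ to that sum has norm at most $\sqrt2\,n^3\|df\|$. Together with \eqref{eq:q}, this yields
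\begin{equation}\label{eq:p}
|\langle p_\omega,f\rangle|\leq\sqrt2\,n^4\|\omega\|^2\|df\|.
\end{equation}

Next, $|1-e^{is}+is-s^2/2|\leq|s|^3/6$ for real $s$, and $\sum_{y\sim x}|\omega(x,y)|^3\leq(2q_\omega(x))^{3/2}$. Since $\omega$ is harmonic, the linear terms cancel in
\[
Le_\omega(x)=e_\omega(x)\sum_{y\sim x}\bigl(1-e^{i\omega(x,y)}\bigr)=e_\omega(x)\bigl(\|\omega\|^2+p_\omega(x)+O(n^{3/2}\|\omega\|^3)\bigr).
\]
We take the inner product with $e_{\omega'}$, and apply \eqref{eq:p} to $f=e_{\omega'-\omega}$. For all $\omega,\omega'\in\Lambda$, we obtain
\begin{equation}\label{eq:main}
\langle Le_\omega,e_{\omega'}\rangle=\|\omega\|^2\langle e_\omega,e_{\omega'}\rangle+O\bigl(n^4\|\omega\|^2(\|\omega\|+\|\omega'\|)\bigr).
\end{equation}
For $\omega'=0$ the left-hand side vanishes. Hence $\E e_\omega=O(n^4\|\omega\|)$ for every nonzero $\omega\in\Lambda$. Applied to $\omega-\omega'$, this gives the first assertion. The second then follows from \eqref{eq:main}.
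\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:A}$]
We write $\lambda_k$ for $\lambda_k(\Gamma)$, and take $c\leq1/2$ sufficiently small. Every connected graph satisfies $\lambda_2\geq|V|^{-2}$, so $n\leq|V|$. Since $\lambda_2\leq n^{-1/c}$ and $n\geq2$, Theorem~\ref{thm:C} with $l=2$ gives
\[
\lambda_n\leq2^{14}n^2\lambda_2\leq n^{-C_3}.
\]
Put $\varepsilon=n^5\sqrt{\lambda_n}$. Then $\varepsilon\leq n^{13}\lambda_2^{1/2}\leq\lambda_2^{1/2-13c}$, and $\lambda_2\leq2^{-1/c}$. So, for $c$ small, each of the terms $O(\varepsilon)$ below is at most $\lambda_2^{1/3}$, and is as small as we need.

Let $\cE$ be the sum of the eigenspaces with eigenvalue less than $\lambda_n$, and let $N=\dim\cE$. Then $N<n$, and $\lambda_k=\lambda_n$ for $N<k\leq n$. Apply Proposition~\ref{prop:waves} with $\mu=\lambda_n$, so that $\eta\leq\varepsilon$. We number the resulting functions so that $Lf_j=\lambda_jf_j$. Let $\Lambda\subseteq\cH$ be the lattice generated by $\omega_1,\ldots,\omega_N$. Let $\mu_1\leq\mu_2\leq\cdots$ be the squared norms of its elements; if $\Lambda=\{0\}$, set $\mu_k=\infty$ for $k\geq2$. We claim that
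\begin{equation}\label{eq:claim}
\min\{\mu_k,\lambda_n\}=(1+O(\varepsilon))\lambda_k\qquad(1\leq k\leq n).
\end{equation}

For $k\leq N$, the distinct lattice vectors $\omega_1,\ldots,\omega_k$ show that $\mu_k\leq(1+O(\varepsilon))\lambda_k$. For $N<k\leq n$, we have $\min\{\mu_k,\lambda_n\}\leq\lambda_n=\lambda_k$. This proves the upper bound in \eqref{eq:claim}.

The lower bound is trivial if $\mu_k\geq\lambda_n$. Otherwise, put $R=\sqrt{\mu_k}<\sqrt{\lambda_n}$, and choose distinct $\xi_1,\ldots,\xi_k\in\Lambda$ of norm at most $R$. Let $f=\sum_ja_je_{\xi_j}$ with $\sum_j|a_j|^2=1$. Since $k\leq n$ and $n^5R\leq\varepsilon$, Lemma~\ref{lem:orth} gives
\[
\|f\|^2\geq1-O(\varepsilon),\qquad\langle Lf,f\rangle\leq(1+O(\varepsilon))R^2.
\]
The functions $e_{\xi_j}$ thus span a space of dimension $k$, and the min-max principle yields $\lambda_k\leq(1+O(\varepsilon))\mu_k$. This proves \eqref{eq:claim}.

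Now let $\Lambda'$ be the orthogonal sum $\Lambda\oplus\sqrt{\lambda_n}\,\Z^n$, and let $\T=\mathrm{Hom}(\Lambda',U(1))$. All vectors of $\Lambda'$ of squared norm less than $\lambda_n$ lie in $\Lambda$, and at least $2n$ vectors have squared norm exactly $\lambda_n$. Hence $\lambda_k(\T)=\min\{\mu_k,\lambda_n\}$ for $k\leq n$, and \eqref{eq:claim} is the first assertion of the theorem.

Finally, define $\Phi(x)\in\T$ by $\Phi(x)(\omega,a)=e_\omega(x)$. The character of $\T$ given by $(\omega_j,0)$ pulls back to $e_{\omega_j}$, which is uniformly within $O(\varepsilon)$ of $f_j$. Let $G$ act on $\Lambda'$ by its isometric action on $\Lambda$, and trivially on the second summand. The identity $e_\omega(gx)=e_\omega(go)\,e_{g^{-1}\omega}(x)$ shows that
\[
(g\cdot\theta)(\xi)=\Phi(go)(\xi)\,\theta(g^{-1}\xi)
\]
defines an action of $G$ on $\T$ for which $\Phi$ is equivariant. Each $g$ acts as an isometric automorphism followed by a translation.
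\end{proof}

\begin{proof}[Proof of Corollaries~$\ref{cor:limits}$ and~$\ref{cor:sharp}$]
In Corollary~\ref{cor:limits}, one inclusion is Theorem~\ref{thm:A}. The other follows from Example~\ref{ex:tori}, because the set of limits is closed. Corollary~\ref{cor:sharp} follows from \eqref{eq:tori} and Theorem~\ref{thm:A} with $n=k+1$.
\end{proof}

\section{Remark on the use of the classification}\label{sec:cfsg}

The classification of finite simple groups enters only through Proposition~\ref{prop:simple}. In a finite primitive subgroup of $\mathrm{SL}_m(\C)$, every abelian normal subgroup consists of scalars. By Jordan's theorem, the order of such a group is therefore bounded in terms of $m$, and the group itself is an invariant spanning set of the matrix algebra. This proves Proposition~\ref{prop:prim}, and hence Theorem~\ref{thm:B}, with the powers of $m$ replaced by other functions of $m$. Steps~3 and~4 then give the conclusion of Theorem~\ref{thm:A} whenever $\lambda_2$ is small enough in terms of $n$. Thus Corollary~\ref{cor:limits}, like Theorem~\ref{thm:C}, is independent of the classification.

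\section{Further questions}\label{sec:q}

\begin{question}
\begin{enumerate}[$(1)$]
\item Does Theorem~$\ref{thm:A}$ hold for every $c<1/2$, with a relative error that tends to $0$ with $\lambda_2$?
\item What is the best exponent in Theorem~$\ref{thm:B}$? Can a polynomial bound be proved without the classification?
\item Is there a family of model spaces that describes the limits of $(h_k/h_2)_{2\leq k\leq n}$ for vertex-transitive graphs with $h_2\to0$, as flat tori do for eigenvalues?
\end{enumerate}
\end{question}

\end{document}
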